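# Planar Directed Feedback Vertex Set and Plane Strong Connectivity Augmentation in Subexponential Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic $2^{O(\sqrt k\log k)}n^{O(1)}$-time algorithm for Directed Feedback Vertex Set on planar digraphs, also with vertex weights. This answers a question open since at least 2010. The best previous bound was $4.24^k n^{O(1)}$.

The algorithm solves a general planar strong connectivity augmentation problem. It gives the same running time for making a connected plane digraph strongly connected with $k$ new non-crossing arcs. Bessy, Gonçalves, Reinald and Thilikos conjectured that this last problem is polynomial-time solvable. We prove that it is NP-complete.

## 1. Introduction

We study three problems. Throughout, $n$ is the input length and *strong* means strongly connected.

- **Planar DFVS.** Delete at most $k$ vertices from a planar digraph to make it acyclic.
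- **Directed-PSCA.** Add at most $k$ arcs to a connected plane digraph, keeping its embedding and creating no crossings, to make it strong.
- **PSCA.** This is the same problem, except that neither the input nor the output may contain a directed cycle of length two.

These problems are linked by duality: a connected plane digraph is acyclic exactly when its dual is strong.

### Previous results

Chen et al. [3] solved DFVS on general digraphs in time $2^{O(k\log k)}n^{O(1)}$. In 2010, Dorn et al. [5] called the existence of a subexponential algorithm for planar digraphs a famous open problem. Bonamy et al. [2] later asked for either $2^{O(k)}n^{O(1)}$ or $n^{O(\sqrt k)}$.

In 2026, Lokshtanov, Saurabh and Xue [10] obtained $4.24^k n^{O(1)}$ randomized time and $8.04^k n^{O(1)}$ deterministic time. Sheng and Xiao [15] gave a kernel of size $O(k^{66}\log^2k)$, which is too large for planar separators to give a subexponential algorithm.

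Bessy et al. [1] solved both augmentation problems in time $2^{O(k)}n^{O(1)}$. They proved PSCA NP-hard and conjectured that Directed-PSCA is in P.

For related problems on general digraphs, Kundu et al. [8] recently saved a power of a logarithm in the exponent. We know of no earlier bound $2^{O(k^{1-\varepsilon})}n^{O(1)}$ for any of the three problems above.

### New results

**Theorem 1.** Given a planar digraph with nonnegative integer vertex weights and an integer $k\ge2$, one can find a minimum-weight feedback vertex set among those of size at most $k$, or report that none exists, in deterministic time $2^{O(\sqrt k\log k)}n^{O(1)}$.

**Theorem 2.** Directed-PSCA can be solved in deterministic time $2^{O(\sqrt k\log k)}n^{O(1)}$. PSCA can be solved in time $n^{O(\sqrt k)}$.

**Theorem 3.** Directed-PSCA is NP-complete, even on acyclic inputs. Hence the conjecture of [1] is false unless P = NP.

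The square root cannot be improved without a corresponding advance on 3-SAT. A $2^{O(k^{1/2-\varepsilon})}n^{O(1)}$ algorithm for Planar DFVS or Directed-PSCA would solve 3-SAT with $m$ clauses in time $2^{O(m^{1-2\varepsilon})}$ (Section 7). We do not determine whether the factor $\log k$ is necessary, or whether PSCA also admits the first bound of Theorem 2.

### Method and credit

The main new step is in Section 3. The instance may have large treewidth, but every solution determines a spanning forest with $O(k)$ trees whose root paths have short descriptions. We sweep the faces one at a time so that the boundary of the swept region contains only about $\sqrt k$ edges outside this forest. Those edges and their root paths determine the entire boundary. We can therefore list all regions that might occur without knowing the solution.

Dynamic programming over a precomputed family of regions is an idea from [12, 13]. Small treewidth of planar strongly connected Steiner subgraphs was exploited in [4]. Our preprocessing adapts the splitting-off argument of Koana and Kumabe [7] and the directed-face bound of Sheng and Xiao [15]. We prove the versions we need.

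## 2. The connector problem

Digraphs may have parallel arcs, and *connected* refers to the underlying graph. The *terminals* of an acyclic digraph are its sources and sinks.

An instance of the **connector problem** consists of an integer $k$ and the following data.

- A planar undirected graph $U$.
- A nonempty acyclic digraph $D$ without isolated vertices, whose underlying graph is a subgraph of $U$.
- A family $\mathcal C$ of *connectors*. Each connector $c$ has a nonnegative weight and a nonempty *body* $V(c)\subseteq V(U)\setminus V(D)$ that is connected in $U$. It also has nonempty sets of *ports* $\mathrm{in}(c),\mathrm{out}(c)\subseteq V(D)$. Each port of $c$ has a $U$-neighbour in $V(c)$.

For $X\subseteq\mathcal C$, form $D+X$ by adding, for each $c\in X$, one vertex $c$ with arcs from $\mathrm{in}(c)$ and to $\mathrm{out}(c)$. We call $X$ a *solution* if $|X|\le k$, its bodies are pairwise disjoint, and $D+X$ is strong. The task is to find a solution of minimum weight.

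Every vertex of $D$ lies on a path from a source to a sink. Hence

$$D+X\text{ is strong}\iff\text{the terminals of }D\text{ are mutually reachable in }D+X.\tag{1}$$

We measure an instance by

$$N=|V(U)\setminus V(D)|+\sum_{c\in\mathcal C}\bigl(|\mathrm{in}(c)|+|\mathrm{out}(c)|\bigr).$$

The size of $D$ does not count towards $N$.

**Theorem 4.** The connector problem can be solved in deterministic time $N^{O(\sqrt k+\log N)}n^{O(1)}$.

We use the following standard facts.

- **Grids [14].** A planar graph with no $g\times g$ grid minor has treewidth $O(g)$.
- **Separators.** For any vertex set $W$ in a graph of treewidth $\tau$, one can delete at most $\tau+1$ vertices so that every remaining component contains at most $|W|/2$ vertices of $W$.
- **Splitting off [11].** Let $z$ have equal in-degree and out-degree in a loopless strong digraph with at least three vertices. The arcs at $z$ can be partitioned into pairs $(xz,zy)$ so that replacing each pair by $xy$ and deleting $z$ leaves a strong digraph.

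## 3. Proof of Theorem 4

We may assume $1\le k\le N$.

Give the $i$th arc of $D$ length $2^i$. If $u$ reaches $v$, there is a unique shortest directed path from $u$ to $v$, which we call *canonical*. Subpaths of canonical paths are canonical. These lengths are unrelated to the connector weights.

### 3.1 Shrinking the graph

**Lemma 5.** In polynomial time, we can either conclude that there is no solution or reduce to $|V(U)|=O(N^4)$ without changing the connectors or the solutions.

*Proof.* If some terminal is not a port, there is no solution. Otherwise let $D'$ be the union of the at most $N^2$ canonical paths between ports. It has no isolated vertices, and it has the same terminals and the same reachability between ports as $D$. By (1), the solutions are unchanged.

Since $D$ is acyclic, two canonical paths visit their common vertices in the same order. By uniqueness, their intersection is empty or a single subpath. A vertex of in-degree or out-degree at least two in $D'$ is an end of such an intersection. There are thus at most $N^4$ such vertices.

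In $U$, keep only $D'$, the graph $U-V(D)$, and the edges joining $U-V(D)$ to ports. Then suppress every non-port vertex of $D'$ whose in-degree and out-degree are both one. This preserves planarity and the solutions. ∎

From now on we work in the reduced instance and recompute the canonical paths there.

### 3.2 A small skeleton

Fix a solution $X$. It is nonempty because $D$ is not strong. The structures in Lemmas 6–9 depend on $X$ and are used only in the analysis.

**Lemma 6.** There are a strong subgraph $Q$ of $D+X$ and a set $Y$ with $X\subseteq Y\subseteq V(Q)$ and $|Y|\le25k$ such that:

1. $Q$ consists of $Y$ and directed paths, called *threads*, whose ends lie in $Y$ and whose interiors are pairwise disjoint and avoid $Y$;
2. every nonempty thread interior is a canonical path containing no terminal.

The two ends of a thread are allowed to coincide.

*Proof.* Give the arcs incident with connectors length one. Let $Q$ be a strong subgraph of $D+X$ that contains $X$ and has minimum total length.

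We rebuild $Q$ by merging disjoint strong subgraphs, called *clusters*. Initially the clusters are the single vertices of $X$. While there are at least two clusters, contract each of them in $Q$ and discard loops. The result is strong. Each of its directed cycles contains a cluster, because $D$ is acyclic. There are two cases.

- Some directed cycle contains $j\ge2$ clusters. Merge them by adding the $j$ paths between them on this cycle.
- Every directed cycle contains exactly one cluster. The contracted graph is connected and every arc lies on a directed cycle. So two cycles $Z_1,Z_2$ through different clusters share a vertex. Add $Z_1$. Then follow $Z_2$ forwards and backwards from its cluster until it first meets $Z_1$, and add these two paths. This merges two clusters using three paths.

In total we add at most $3(|X|-1)$ paths. The interior of each is disjoint from everything built before it. By minimality, the final cluster is $Q$.

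Let $Y_0$ consist of $X$ and the ends of the added paths. Then $|Y_0|\le7k$, and every other vertex of $Q$ has in-degree and out-degree one. Cutting the added paths at $Y_0$ gives at most $9k$ paths.

A terminal in the interior of one of these paths is next to a connector on it, so it is the first or last interior vertex. Add these at most $18k$ terminals to $Y_0$ to obtain $Y$, and cut again to obtain the threads.

If a thread interior were not canonical, replacing it by the canonical path with the same ends would give a shorter strong subgraph containing $X$. ∎

### 3.3 A spanning forest with short descriptions

Remove parallel edges from $U$ and extend it to a plane triangulation. The digraph $D$ does not change.

Fix a spanning tree $T_0$ of $U$. For each connector $c$, fix a spanning tree $T_c$ of its body and a root $r_c\in V(c)$. For $v\in V(D)$, put $V(v)=\{v\}$ and $r_v=v$.

An edge set of $U$ is *elementary* if it is a single edge, a path in $T_0$, a path in some $T_c$, or a canonical path. There are $N^{O(1)}$ elementary sets, and they do not depend on $X$. Sums of edge sets are taken modulo two.

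A *node* is an element of $V(D)\cup\mathcal C$. A terminal *serves* itself. A connector $c$ *serves* the sources in $\mathrm{out}(c)$ and the sinks in $\mathrm{in}(c)$.

**Lemma 7.** $U$ has a spanning forest $F$, with one tree $F_y$ for each $y\in Y$, such that:

1. $F_y$ contains $V(y)$;
2. if a thread joins distinct $y,y'\in Y$, then an edge of $U$ joins $F_y$ and $F_{y'}$;
3. $y$ serves every terminal in $F_y$;
4. for each vertex $v$ of $F_y$, the path $\rho(v)$ from $v$ to $r_y$ in $F$ is a sum of at most four elementary sets.

*Proof.* Start with the disjoint trees $T_c$ for $c\in X$ and the single vertices of $Y\setminus X$. Extend this forest in three steps.

First, for each thread starting at $y$ with nonempty interior, add that interior and an edge joining its first vertex to $V(y)$.

Second, consider each terminal outside $Y$. It is not yet in the forest, by Lemma 6. Since $D+X$ is strong, some $c\in X$ serves it. Join it to $V(c)$ by one edge.

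Third, root $T_0$ at a vertex already in the forest. Join each remaining vertex to its parent in $T_0$.

Properties 1–3 follow from the construction. The path $\rho(v)$ consists of a path in $T_0$, part of a thread interior, one edge, and a path in some $T_c$, any of which may be absent. This proves property 4. ∎

### 3.4 Sweeping the faces

For a set $R$ of faces of $U$, let $\partial R$ be the set of edges incident with exactly one face in $R$. Every vertex has even degree in $\partial R$.

**Lemma 8.** There is an integer $h=O(\sqrt k+\log N)$, depending only on $k$ and $N$, with the following property. The faces of $U$ can be ordered $f_1,\dots,f_m$ so that each $R_i=\{f_1,\dots,f_i\}$ satisfies

$$|\partial R_i\setminus E(F)|\le h.$$

*Proof.* Let $H$ be the spanning subgraph of the dual of $U$ formed by the duals of edges outside $F$. It is planar and has maximum degree at most three. We need an ordering of $V(H)$ in which at most $h$ edges leave each prefix.

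Extend $F$ to a spanning tree of $U$ by adding $|Y|-1$ edges. The duals of the edges outside this tree form a spanning tree of the dual. Thus $H$ is a tree plus $|Y|-1$ extra edges. Let $W$ be the set of ends of the extra edges, so $|W|\le50k$.

Consider an induced subgraph of $H$ with at most $a$ vertices, at most $b$ of which lie in $W$. It is a forest plus at most $3b/2$ edges. Cycle rank does not increase under taking minors, and the $g\times g$ grid has cycle rank $(g-1)^2$. So this subgraph has treewidth $O(\sqrt b+1)$.

By two applications of the separator fact, we can delete $O(\sqrt b+1)$ vertices so that every component has at most $a/2$ vertices and at most $b/2$ vertices of $W$. Put the deleted vertices first. Then list the components one after another, ordering each recursively.

The edges leaving a prefix are incident with deleted vertices or lie inside a single component. Their maximum number therefore satisfies

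$$\kappa(a,b)\le O(\sqrt b+1)+\kappa(a/2,b/2).$$

Hence $\kappa(a,b)=O(\sqrt b+\log a)$. Finally, $m=O(N^4)$ by Lemma 5. ∎

Let $\mathcal R$ be the family of face sets whose boundary is a sum of at most $9h$ elementary sets. A boundary determines its face set up to complementation. So $\mathcal R$ can be listed in time $N^{O(h)}$, without knowing $X$.

For $y\in Y$, let $I_y$ be the smallest interval of indices containing every $i$ for which $f_i$ has a vertex in $F_y$.

**Lemma 9.** Every $R_i$ belongs to $\mathcal R$. Every index belongs to at most $2h+3$ of the intervals $I_y$.

*Proof.* Put

$$Z=\sum_{uv\in\partial R_i\setminus E(F)}\bigl(\{uv\}+\rho(u)+\rho(v)\bigr).$$

Each summand comes from a walk between roots of $F$. So $Z+\partial R_i$ has even degree at every non-root vertex. It is also contained in $E(F)$.

A nonempty subset of $E(F)$ has two vertices of degree one in the same tree, and at most one of them is a root. Therefore $Z=\partial R_i$. By Lemmas 7 and 8, this is a sum of at most $9h$ elementary sets.

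Now suppose $i\in I_y$. At most three trees have a vertex on $f_i$. Any other such tree $F_y$ touches a face in $R_i$ and a face outside $R_i$. Being connected, it contains an end of an edge of $\partial R_i$.

The component of $\partial R_i$ containing that edge has even degrees, so it is not a subgraph of the tree $F_y$. Hence some edge of $\partial R_i\setminus E(F)$ has an end in $F_y$. At most $2h$ trees have this property. ∎

### 3.5 The dynamic program

Try every connector $r$ as a root. A *token* consists of a node $y$, two labels $\alpha,\beta\in\{0,\dots,25k\}$, and a nonempty interval of steps during which it is *active*. Only a token with node $r$ may have a zero label.

Say that a node $x$ *leads to* a node $y$ if $x$ reaches $y$ in $D+(\{x,y\}\cap\mathcal C)$.

A *certificate* consists of an ordering $f_1,\dots,f_m$ of the faces, with every prefix $R_i$ in $\mathcal R$, and a collection of tokens satisfying the following conditions.

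- **(C1)** At most $2h+3$ tokens are active at each step. At most $k$ tokens in total are connectors.
- **(C2)** A token with node $y$ is active at step $i$ whenever $f_i$ has a vertex in $V(y)$. Tokens active at a common step have disjoint sets $V(y)$.
- **(C3)** Every terminal on $f_i$ is served by a token active at step $i$.
- **(C4)** Every token with $\alpha>0$ shares a step with a token that leads to it and has first label $\alpha-1$. Every token with $\beta>0$ shares a step with a token that it leads to and that has second label $\beta-1$.

**Lemma 10.** The connector sets of certificates are exactly the solutions containing $r$.

*Proof.* Let $X$ be a solution containing $r$. Use the ordering from Lemma 8, and one token for each $y\in Y$, active on $I_y$. Its labels are its distances from $r$ and to $r$ in $Q$, counted in threads.

Lemma 9 gives the condition on prefixes and (C1). Lemma 7 gives (C2) and (C3). Two trees joined by an edge touch a common face, so Lemma 7 also gives (C4).

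Conversely, take a certificate with connector set $X$. If the sets $V(y)$ of two tokens shared a vertex, both tokens would be active at a face containing it. This would violate (C2). So the tokens have distinct nodes, and the bodies in $X$ are disjoint.

By (C3), there is at least one token. Following decreasing labels in (C4) shows that $r\in X$, and that every token is reachable from $r$ and reaches $r$ in $D+X$. By (C3), $r$ reaches every source and every sink reaches $r$. Every vertex of $D$ lies on a source-to-sink path, so $D+X$ is strong. ∎

We find a minimum-weight certificate by a shortest-path computation. A state at step $i$ records:

- the region $R_i\in\mathcal R$ and its last face $f_i$;
- the nodes and labels of the active tokens;
- two bits per active token, recording which requirements in (C4) have been met so far;
- the number of connector tokens started so far.

A transition ends some tokens, adds one face, starts some tokens, and updates the bits and the counter. Its cost is the weight of the connectors it starts.

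A token for $y$ may start at step $i$ only if no face of $R_{i-1}$ touches $V(y)$. It may end after step $i$ only if every face touching $V(y)$ lies in $R_i$ and its requirements in (C4) have been met. All remaining conditions are checked within a single state. We start from the empty region, and accept when all faces have been added and all active tokens may end.

There are $N^{O(h)}$ states, and each possible transition can be checked in polynomial time. This proves Theorem 4. ∎

## 4. Keeping few connectors

A connector is *plain* if it has exactly one in-port and one out-port, and its body is a single vertex belonging to no other body. Let $P$ be the set of all terminals and all ports of non-plain connectors.

The next lemma adapts the argument of [7], which treats the case where all connectors are single arcs.

**Lemma 11.** In polynomial time, we can discard all but $O(|P|^2k^2)$ plain connectors, together with their bodies, without changing the optimum.

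*Proof.* Regard plain connectors as weighted arcs, and give the arcs of $D$ weight zero. For all $u,v\in P$ and $0\le j\le k$, store a minimum-weight $u$–$v$ walk that uses arcs of $D$ and at most $j$ plain connectors, if one exists. It can be found by a shortest-path computation in $j+1$ copies of $D$. Keep only the plain connectors on stored walks.

Let $X=X_0\cup X_1$ be a solution, where $X_1$ is its set of plain connectors. We build a digraph $M$ on $V(D)$.

For each $a\in A(D)\cup X_1$, take a walk from a source through $a$ to a sink, with all its other arcs in $D$. Add fresh copies of the arcs of this walk to $M$. Also add all arcs in $\mathrm{in}(c)\times\mathrm{out}(c)$ for each $c\in X_0$.

The digraph $M$ is strong and contains exactly one copy of each member of $X_1$. Every vertex outside $P$ has equal in-degree and out-degree. Split off these vertices one at a time, discarding loops throughout.

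We obtain a strong digraph on $P$. Each of its arcs either comes from $X_0$ or represents a walk in $D+X_1$. These walks together use each member of $X_1$ at most once.

Replace each walk using $j$ plain connectors by the stored walk with the same ends and bound $j$. The connectors on the new walks, together with $X_0$, form a set whose size and weight are at most those of $X$. Its bodies are disjoint, so it is a solution by (1). ∎

To bound $P$, we use a count of Guattery and Miller [6], also used in [1].

Let $D$ be a connected acyclic plane digraph with at least two vertices. A corner of a face is a *local source* if both its arcs leave its vertex, and a *local sink* if both enter. Let $\lambda(f)$ be the number of these *local terminals* on the face $f$.

Since $D$ is acyclic, $\lambda(f)$ is a positive even number. The boundary of $f$ consists of directed paths from local sources to local sinks.

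**Lemma 12.** If $D$ has $t$ terminals, then $\sum_{f:\lambda(f)\ge4}\lambda(f)<4t$.

*Proof.* There are $2|A(D)|$ corners. Every nonterminal vertex has at least two corners that are not local terminals. Hence

$$\sum_f\lambda(f)\le2|A(D)|-2(|V(D)|-t).$$

Euler's formula gives $\sum_f(\lambda(f)-2)\le2t-4$. All terms are nonnegative, and $\lambda\le2(\lambda-2)$ when $\lambda\ge4$. ∎

## 5. Planar DFVS: proof of Theorem 1

Let $G$ be the input digraph. In this section a *feasible set* is a feedback vertex set of size at most $k$.

### 5.1 Bounding the directed faces

A face is *directed* if its boundary is a directed closed walk. We reduce to $O(k^3)$ directed faces per component. This bound is due to [15]. The rules below achieve it while also respecting weights.

To *force* a vertex is to put it in the answer, delete it, and decrease $k$ by one. This is safe if every feasible set contains it. We reject if $k$ becomes negative. We repeatedly apply the first applicable rule below.

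**Rule 1.** Force any vertex with a loop. Delete all arcs and vertices that lie on no directed cycle.

For distinct vertices $u,v$, a *piece* is either an arc between $u$ and $v$, or a connected component of $G-\{u,v\}$ together with all its incident arcs.

**Rule 2.** If $k+1$ pieces each contain a directed cycle avoiding $u$, force $v$.

This is safe because these cycles are disjoint outside $v$.

**Rule 3.** Suppose $u,v$ have more than $4k+2$ pieces. Mark:

- every piece containing a directed cycle that avoids $u$ or avoids $v$;
- $k+1$ pieces containing a directed path from $u$ to $v$, or all such pieces if there are fewer;
- likewise, up to $k+1$ pieces containing a directed path from $v$ to $u$.

Since Rule 2 does not apply, at most $4k+2$ pieces are marked. Delete an unmarked piece $B$, keeping $u$ and $v$.

To see that this is safe, first note that a feasible set of $G$ restricts to one of the smaller graph. Conversely, let $S$ be feasible in the smaller graph, and suppose a directed cycle of $G-S$ uses $B$.

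This cycle contains both $u$ and $v$, either because it leaves $B$ or because $B$ is unmarked. It consists of two paths between $u$ and $v$, each within one piece. If such a path lies in $B$, then $k+1$ marked pieces contain paths in the same direction, and one of those paths avoids $S$. Substituting gives a directed closed walk that avoids $S$ in the smaller graph, a contradiction.

When Rules 1–3 do not apply, every component is strong. Embed each component separately.

Any two vertices $u,v$ now lie together on at most $4k+2$ faces. Indeed, suppose they share $q\ge2$ faces, and draw a curve from $u$ to $v$ in each. These curves cut the sphere into $q$ regions. Every region contains an arc, since the faces are distinct. Apart from $u$ and $v$, each piece of this component lies in one region. So there are at least $q$ pieces.

**Rule 4.** Force any vertex $v$ lying on more than $k(4k+2)$ directed faces.

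A feasible set meets every directed face. If it avoids $v$, each of its vertices meets at most $4k+2$ of the faces at $v$. So the rule is safe.

Every rule shrinks the graph, so the process takes polynomial time. At the end, reject if some component has more than $k^2(4k+2)$ directed faces, since $k$ vertices cannot meet them all.

It now suffices to solve each component for every budget $j\le k$. The answers are combined by a knapsack computation over the budgets.

### 5.2 Passing to the dual

Let $G$ now be one remaining component, and let $D$ be its directed dual. We use planar cycle–cut duality: the dual of a directed cycle is a directed cut, and the dual of a directed cut contains a directed cycle.

Since $G$ is strong and contains a cycle, $D$ is connected, acyclic, and has at least two vertices. Its terminals are the directed faces of $G$, so there are $O(k^3)$ of them.

Each vertex $v$ of $G$ corresponds to a face $f_v$ of $D$. Create a connector $c_v$ with the weight of $v$. Its body is one new vertex inside $f_v$. Its in-ports are the vertices at the local sinks of $f_v$, and its out-ports are those at the local sources. Joining each body to its ports gives a planar graph $U$.

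**Lemma 13.** $G-S$ is acyclic if and only if $D+\{c_v:v\in S\}$ is strong.

*Proof.* Consider a nonempty proper set $Z\subset V(D)$ that no arc of $D$ enters. The augmented digraph is strong exactly when, for every such $Z$, some chosen connector has an in-port outside $Z$ and an out-port in $Z$.

The boundary of $f_v$ is connected and consists of directed paths from out-ports to in-ports. So $c_v$ has this property exactly when an arc of $f_v$ leaves $Z$.

Thus the augmented digraph is strong exactly when the faces $f_v$, for $v\in S$, contain an arc of every directed cut. By duality, this says that $S$ meets every directed cycle of $G$. ∎

The connector $c_v$ is plain whenever $\lambda(f_v)=2$. By Lemma 12, the other connectors have $O(k^3)$ ports in total, counted with multiplicity. So $|P|=O(k^3)$, and Lemma 11 reduces the instance to $N=O(k^8)$.

Theorem 4 now gives running time

$$k^{O(\sqrt k+\log k)}n^{O(1)}=2^{O(\sqrt k\log k)}n^{O(1)}.$$

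This proves Theorem 1. ∎

## 6. Plane augmentation: proof of Theorem 2

A *link* is a possible new arc between two corners of one face. A set of links can be drawn without crossings exactly when no two have four distinct corners that alternate around a face.

Any family of links can be represented by connectors. View each face as a disk with its corners on the boundary. Draw the links as chords in general position, with opposite links side by side. Put a new vertex at every crossing, and one more on every link.

Each link becomes a connector of weight one. Its body is the set of new vertices on it, its in-port is its tail, and its out-port is its head. Two bodies are disjoint exactly when their links do not cross.

**Directed-PSCA.** We use two results of [1].

- In polynomial time, an instance can be split into connected acyclic plane instances, possibly with parallel arcs, whose optimal values sum to its optimal value [1, Lemma 5 and its proof].
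- A connected acyclic instance has an optimal augmentation in which every link joins local terminals of its face [1, Lemma 6].

Consider one such acyclic instance with at least two vertices. Every terminal must be incident with a new arc, so reject if there are more than $2k$ terminals.

In a face with $\lambda=2$, offer only the link from the local sink to the local source. The opposite link adds no reachability. The offered link is a plain connector.

In every other face, offer all links between local terminals. By Lemma 12, these faces have $O(k)$ local terminals in total. They give $O(k^2)$ links and $O(k^4)$ crossings.

Here $|P|=O(k)$, so Lemma 11 gives $N=O(k^4)$. Theorem 4 yields the claimed bound.

**PSCA.** Assume the input $D$ is not already strong. Offer all links between distinct nonadjacent vertices, and build $U$ as above. Then contract each strong component of $D$, in both $D$ and $U$. This gives a connector instance with $N=n^{O(1)}$.

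We must check that a minimum solution creates no directed cycle of length two. Suppose it contains links $xy$ and $yx$, and remove both. Every vertex is then reachable from $x$ or $y$, and reaches $x$ or $y$.

If neither of $x,y$ reached the other, their reachable sets would partition the vertices, with no arc between the parts. This contradicts the connectivity of $D$. So one of the two links is redundant, contradicting minimality. Parallel links are also redundant.

Theorem 4 therefore solves PSCA in time $n^{O(\sqrt k+\log n)}$. This is $n^{O(\sqrt k)}$ when $k\ge\log^2n$. For smaller $k$, the $2^{O(k)}n^{O(1)}$ algorithm of [1, Theorem 2] already runs in time $n^{O(\sqrt k)}$. ∎

## 7. NP-completeness: proof of Theorem 3

Membership in NP is clear. We reduce from Planar 3-SAT [9], in which each clause has at most three distinct variables and the variable–clause incidence graph is planar.

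We may assume the incidence graph is connected. Two components can be joined by a clause containing one variable from each and a fresh variable.

### Construction

Follow a plane drawing of the incidence graph.

Replace a variable with $d$ occurrences by a *ring* of $8d$ small closed disks, called *beads*. Consecutive beads touch at one point, called a *contact*. Beads are otherwise disjoint. Label the beads alternately *source* and *sink*, and label the contacts alternately *true* and *false*.

Replace each clause $C$ by a closed topological disk $\Delta_C$ with one arm along each of its incidence edges. These clause disks are pairwise disjoint. Each arm contains a *block* of four consecutive beads of the corresponding ring. The boundary of $\Delta_C$ meets that ring only at the two contacts at the ends of the block.

These two contacts have the same label. Place the block so that this label is the truth value satisfying the literal. Starting the $i$th block at position $8i$ or $8i+1$ achieves this, and leaves at least three beads between consecutive blocks.

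The boundaries of all beads and clause disks form a connected plane graph $\Gamma$ whose vertices are the contacts. Let $D$ be its dual. Each edge of $D$ crosses exactly one of these boundaries. Orient the edges out of source beads, into sink beads, and out of clause disks.

The digraph $D$ is acyclic, since the function

$$[\text{inside a sink bead}]-[\text{inside a source bead}]-[\text{inside a clause disk}]$$

increases along every arc. Subdivide each arc once to make $D$ simple.

Each bead is a source or sink vertex of $D$, according to its label. The faces of $D$ correspond to contacts. The face of a contact contains exactly two beads, namely those touching there. Set $k$ to half the number of beads.

### From an augmentation to an assignment

Suppose at most $k$ links make $D$ strong. Each of the $k$ sink beads needs an outgoing link, and each of the $k$ source beads needs an incoming link. So every link goes from a sink bead to a touching source bead, and the links form a perfect matching of the beads.

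On each ring, this matching uses either all true contacts or all false contacts. Give the variable the corresponding value.

For a clause $C$, consider the vertices of $D$ representing faces inside $\Delta_C$, together with the subdivision vertices between them. No arc of $D$ enters this set, so some link does. That link uses a contact on the boundary of $\Delta_C$. Hence the corresponding literal is true.

### From an assignment to an augmentation

Given a satisfying assignment, add a link from the sink bead to the source bead at each contact labelled with its variable's value. This adds $k$ links, at most one in each face of $D$, so there are no crossings.

We show that the result is strong. The subdivisions do not affect this, so we ignore them. Call a face of $\Gamma$ *open* if it is not a bead.

The clause boundaries cut the rings into *stretches* of at least three beads. A stretch has one open face along each side, say $L$ and $L'$, possibly equal. Its source beads have arcs to both, and its sink beads have arcs from both.

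A stretch has two consecutive internal contacts, so it contains a link $t\to s$. The cycles

$$s\to L\to t\to s\qquad\text{and}\qquad s\to L'\to t\to s$$

put $L$ and $L'$ in the same strong component.

The exterior of the clause disks is connected, and is divided into open faces only by stretches. So all its open faces lie in one strong component $O$. For the same reason, all open faces inside $\Delta_C$ lie in one strong component $I_C$. The arcs across the boundary of $\Delta_C$ show that $I_C$ reaches $O$.

Now take a true literal of $C$. Both end contacts of its block carry links. The block has even length, so one of its end beads is a source $s$. The link into $s$ comes from a sink bead $t$ outside all clause disks. This gives a path

$$O\to t\to s\to I_C.$$

Thus all open faces lie in one strong component. Finally, every bead is an end of a link, and every link extends to a directed path between open faces. The augmented digraph is therefore strong. ∎

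### The square-root barrier

Lichtenstein's reduction [9] turns a 3-CNF formula with $m$ clauses into a planar one with $O(m^2)$ clauses. Our construction then has $k=O(m^2)$.

The standard reduction to Planar Vertex Cover [9] also gives $k=O(m^2)$. Replacing each edge by two opposite arcs turns that instance into one of Planar DFVS.

So, for $0<\varepsilon<1/2$, a $2^{O(k^{1/2-\varepsilon})}n^{O(1)}$ algorithm for either problem would solve 3-SAT in time $2^{O(m^{1-2\varepsilon})}$.

## References

1. S. Bessy, D. Gonçalves, A. Reinald, D. M. Thilikos. *Plane Strong Connectivity Augmentation.* arXiv:2512.17904, 2025.
2. M. Bonamy, Ł. Kowalik, J. Nederlof, Mi. Pilipczuk, A. Socała, M. Wrochna. *On Directed Feedback Vertex Set parameterized by treewidth.* arXiv:1707.01470, 2017.
3. J. Chen, Y. Liu, S. Lu, B. O'Sullivan, I. Razgon. *A fixed-parameter algorithm for the directed feedback vertex set problem.* J. ACM 55(5), 2008.
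4. R. Chitnis, A. E. Feldmann, M. Hajiaghayi, D. Marx. *Tight bounds for planar strongly connected Steiner subgraph with fixed number of terminals (and extensions).* SIAM J. Comput. 49, 2020.
5. F. Dorn, F. V. Fomin, D. Lokshtanov, V. Raman, S. Saurabh. *Beyond Bidimensionality: Parameterized Subexponential Algorithms on Directed Graphs.* arXiv:1001.0821, 2010.
6. S. Guattery, G. L. Miller. *A contraction procedure for planar directed graphs.* SPAA 1992.
7. T. Koana, S. Kumabe. *Single-Exponential Algorithms and a Polynomial Kernel for Strong Connectivity Augmentation.* arXiv:2609.11160, 2026.
8. M. Kundu, F. Panolan, S. Saurabh, J. Xue, M. Zehavi. *After ETH: Foundations of Subexponential Parameterized Algorithms.* arXiv:2612.03668, 2026.
9. D. Lichtenstein. *Planar formulae and their uses.* SIAM J. Comput. 11, 1982.
10. D. Lokshtanov, S. Saurabh, J. Xue. *Single-Exponential Algorithms for Directed Feedback Vertex Set on Planar Digraphs.* arXiv:2609.32728, 2026.
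11. W. Mader. *Konstruktion aller n-fach kantenzusammenhängenden Digraphen.* European J. Combin. 3, 1982.
12. D. Marx, Mi. Pilipczuk. *Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams.* ESA 2015.
13. D. Marx, Ma. Pilipczuk, Mi. Pilipczuk. *On subexponential parameterized algorithms for Steiner Tree and Directed Subset TSP on planar graphs.* FOCS 2018.
14. N. Robertson, P. Seymour, R. Thomas. *Quickly excluding a planar graph.* J. Combin. Theory Ser. B 62, 1994.
15. Z. Sheng, M. Xiao. *A Polynomial Kernel for Planar Directed Feedback Vertex Set.* arXiv:2609.23669, 2026.
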